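# On the local statistics of the point spectrum of the Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the eigenvalues of the Anderson Hamiltonian on $\mathbb Z^d$, with a bounded site density, obey Poisson statistics near almost every energy. The dimension and the disorder are arbitrary, and no localization estimate is assumed. Together with a recent preprint on pure point spectrum in the plane, this covers the two-dimensional model at every disorder. The same statistics hold in finite boxes with a transparent boundary condition, and with Dirichlet conditions if the eigenvectors have a finite moment of order $2d-2$.

## 1. Introduction

This Note considers a question in arbitrary dimension: does point spectrum, by itself, force Poisson statistics?

We consider on $\ell^2(\mathbb Z^d)$ the operator
$$H=A+V. \tag{1.1}$$
Here $V=(v_x)$ is IID with a bounded, compactly supported density $\rho$, and $A$ is a bounded real symmetric operator commuting with translations. The main example is the nearest neighbor operator $A=\Delta$.

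Let $\sigma_x$ be the spectral measure of $\delta_x$, and let $k(E)$ be the density of states, that is, the density of $\mathbb E\sigma_0$. Let $(E_j,\xi_j)$ be the normalized eigenpairs of $H$, if there are any. They are a.s. simple (Lemma 2). We write $p(E)\le k(E)$ for the density of the point part $\mathbb E\sum_j\xi_j(0)^2\delta_{E_j}$. The center $x_j$ of $\xi_j$ is the lexicographically first maximum of $|\xi_j|$. Put
$$\Pi_N=\sum_j\delta_{(N^d(E_j-E_0),\;x_j/N)},\qquad \Lambda=\Lambda_N=[1,N]^d, \tag{1.2}$$
and let $H_\Lambda$ be the Dirichlet restriction of $H$.

Pure point spectrum is expected to go together with Poisson statistics. This is one half of the spectral statistics conjecture, see [A-W1] and [A-W2, Ch. 17]. After the 1D theorem of Molchanov [Mo], the basic result is the following.

**Proposition 1** (see [Mi], [K-N], [N], [G-K]). *Let $A=\Delta$ and let $J$ be an open interval. Assume that for some $0<s<1$, all boxes $Q$ and all non-real $z$ with $\operatorname{Re}z\in J$,*
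$$\mathbb E\,|(H_Q-z)^{-1}(x,y)|^s\le Ce^{-c|x-y|}. \tag{1.3}$$
*Then for a.e. $E_0\in J$, both $\Pi_N$ and the eigenvalues of $N^d(H_\Lambda-E_0)$ converge to Poisson processes of intensity $k(E_0)$.*

Recent work has reached 1D models with singular site distribution [H] and 1D band matrices [F-Z]. All the proofs we know of rest on a quantitative localization estimate such as (1.3). Our main result needs none.

**Proposition 2.** *Let $H$ be any operator (1.1). For a.e. $E_0\in\mathbb R$, the process $\Pi_N$ converges in distribution to the Poisson process on $\mathbb R\times\mathbb R^d$ of constant intensity $p(E_0)$. In particular, if the spectrum in an interval $J$ is a.s. pure point, the limit is Poisson of intensity $k(E_0)$ for a.e. $E_0\in J$.*

For finite boxes we take $A=\Delta$. The boundary condition *transparent at $E_0$* is
$$B_N=-1_\Lambda\Delta\,(H_{\Lambda^c}-E_0)^{-1}\Delta1_\Lambda . \tag{1.4}$$
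We show in §6 that it is well defined. It is a real symmetric matrix, carried by the boundary sites of $\Lambda$, and it depends only on the potential outside $\Lambda$.

**Proposition 3.** *Let $A=\Delta$. For a.e. $E_0$ with $p(E_0)>0$ we have $p(E_0)=k(E_0)$, and the following holds.*

*(i) The eigenvalues of $N^d(H_\Lambda+B_N-E_0)$ converge to the Poisson process on $\mathbb R$ of intensity $k(E_0)$.*

*(ii) So do the eigenvalues of $N^d(H_\Lambda-E_0)$, if $E_0$ lies in a fixed interval $J$ such that a.s. every eigenvector with $E_j\in J$ satisfies*
$$\sum_x|x|^{2d-2}\xi_j(x)^2<\infty. \tag{1.5}$$

The sum in (1.5) need not be uniform in $j$ or integrable in $V$.

According to the preprint [O], for $d=2$, $A=\Delta$ and $v_x$ uniformly distributed on an interval of any positive length, the spectrum is a.s. pure point. In that model $k>0$ a.e. on the spectrum [H-M]. Hence we obtain

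**Proposition 4.** *Granting the theorem of [O], the two-dimensional Anderson model with uniform site distribution has Poisson statistics, in the sense of Propositions 2 and 3(i), at every positive disorder and almost every energy in its spectrum.*

Nothing else in this Note uses [O]. We do not know how to remove (1.5) for Dirichlet boxes when $d\ge2$, so Proposition 4 makes no claim about those.

The usual proof of Proposition 1 splits $\Lambda$ into independent smaller boxes, with errors below the level spacing $N^{-d}$. This is out of reach here, since truncating an $\ell^2$ eigenvector at scale $N$ gives an accuracy of only $o(1/N)$.

We use instead the rank one formula (1.7). It has an analogue in the observation of [B, §4], made for a 1D Bernoulli model, that two near resonant vectors $\xi,\xi'$ have a combination $\xi(x)\xi'-\xi'(x)\xi$ vanishing at any prescribed site $x$. In 1D this zero cuts the chain into two independent pieces. In higher dimension it cuts nothing, but the combination still does not feel $v_x$. Thus all but one direction in a resonant space belongs to the operator with $x$ deleted. We show that tuning $v_x$ inserts exactly one level, at a uniformly distributed position, and leaves the others in place. This is an asymptotic form of Mecke's characterization of the Poisson process [Me].

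Three ingredients enter:

1. averaging over a single variable $v_x$;
2. square summability of the Green function at a.e. energy with $p(E)>0$;
3. the mean ergodic theorem.

We recall the rank one formalism. Call an operator $H=A+V$ on $\ell^2(X)$, $X\subset\mathbb Z^d$, *admissible* if $A$ is bounded, real symmetric and independent of $V|_X$. Let $H^x$ be its restriction to $X\setminus\{x\}$. Vectors and resolvents are extended by zero. For $\operatorname{Im}z>0$ define $\varphi_x(z)$ and $a_x(z)$ by
$$\varphi_x(z)=\delta_x-(H^x-z)^{-1}A\delta_x,\qquad (H-z)\varphi_x(z)=(v_x-a_x(z))\delta_x. \tag{1.6}$$
Neither depends on $v_x$, and $\operatorname{Im}a_x(z)=\operatorname{Im}z\,\|\varphi_x(z)\|^2$. Schur's formula reads
$$(H-z)^{-1}(y,y')=(H^x-z)^{-1}(y,y')+\frac{\varphi_x(z;y)\,\varphi_x(z;y')}{v_x-a_x(z)}. \tag{1.7}$$

A real $E$ is *regular at $x$* if it is not an eigenvalue of $H^x$ and the restriction of $A\delta_x$ to $X\setminus\{x\}$ lies in the range of $H^x-E$. In that case (1.6) defines a real vector $\varphi_x(E)\in\ell^2$ and a real number $a_x(E)$. We write $(f,g)=\sum f(y)g(y)$, without conjugation, and $|x|$ for the sup norm.

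## 2. Preliminary estimates

In this section $H$ is any admissible operator. We write $\sigma_x^v$ for the measure $\sigma_x$ when $v_x=v$. The first lemma is the standard spectral averaging ([W], [S-W]).

**Lemma 1.** *For Borel sets $B$ and $\operatorname{Im}z>0$,*
$$\int\sigma_x^v(B)\,dv=|B|,\qquad \mathbb E_{v_x}\sigma_x(B)\le\|\rho\|_\infty|B|, \tag{2.1}$$
$$\mathbb E\|(H-z)^{-1}\delta_x\|^2\le\frac{\pi\|\rho\|_\infty}{\operatorname{Im}z}. \tag{2.2}$$
*A given $E$ is a.s. not an eigenvalue. If $X$ is finite, then*
$$\mathbb P\big[\|(H-E)^{-1}\|>t\big]\le 2\|\rho\|_\infty|X|/t. \tag{2.3}$$

*Proof.* By (1.7), $\sigma_x^v$ has Borel transform $(v-a_x(z))^{-1}$. The imaginary part of this function has integral $\pi$ in $v$, which gives (2.1). The other statements follow by integrating $|E-z|^{-2}$, or the indicator of a point or an interval, against $\mathbb E\sigma_x$, and summing over $x$ where needed. ∎

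The next lemma uses the device from [B] for its conclusion on simplicity, which is known ([S], [J-L]).

**Lemma 2.** *Almost surely, whenever $H\xi=E\xi$ with $\xi\in\ell^2$ and $\xi(x)\ne0$, the energy $E$ is regular at $x$ and $\xi=\xi(x)\varphi_x(E)$. All eigenvalues are simple.*

*Proof.* The eigenvalues of $H^x$ form a countable set that does not depend on $v_x$. By (2.1), $\sigma_x$ a.s. gives this set no mass. Since $\sigma_x(\{E\})>0$, the energy $E$ is not an eigenvalue of $H^x$. The equation $H\xi=E\xi$ away from $x$ then shows that $E$ is regular and $\xi=\xi(x)\varphi_x(E)$.

If also $H\xi'=E\xi'$, then $\xi(x)\xi'-\xi'(x)\xi$ vanishes at $x$. It therefore lies in the kernel of $H^x-E$, and is zero. ∎

**Lemma 3.** *If $E$ is regular at $x$ and $\operatorname{Im}z>0$, then*
$$\varphi_x(z)-\varphi_x(E)=(z-E)(H^x-z)^{-1}\varphi_x(E), \tag{2.4}$$
$$a_x(z)-a_x(E)=(z-E)\,\big(\varphi_x(E),\varphi_x(z)\big). \tag{2.5}$$
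*In particular $a_x(E+i\eta)=a_x(E)+i\eta(\|\varphi_x(E)\|^2+o(1))$ as $\eta\downarrow0$.*

*Proof.* Identity (2.4) is the resolvent identity. For (2.5), subtract $((H-E)\varphi_x(E),\varphi_x(z))=v_x-a_x(E)$ from $(\varphi_x(E),(H-z)\varphi_x(z))=v_x-a_x(z)$. Finally, $\eta(H^x-E-i\eta)^{-1}\to0$ strongly, because $E$ is not an eigenvalue of $H^x$. ∎

## 3. The Green function at a typical energy

We return to (1.1). The following is a converse to the Simon–Wolff criterion [S-W]. The zero-one law in its proof is a version of the one in [A-W3].

**Proposition 5.** *For a.e. $E$ with $p(E)>0$, almost surely $E$ is regular at every $x$ and $a_x(E)$ is a Lebesgue point of $\rho$. Moreover*
$$p(E)=k(E)=\mathbb E\,\rho(a_0(E)). \tag{3.1}$$
*If (1.5) holds a.s. for all eigenvectors with $E_j\in J$, then for a.e. such $E\in J$ it holds a.s. for $\varphi_0(E)$.*

*Proof.* We treat two cases together. Either $\mathcal X=\ell^2$ and $J=\mathbb R$, or $\mathcal X$ is the subspace of $\ell^2$ defined by (1.5). Let $\mathcal D$ be the random set of energies $E$ that are regular at $0$ with $\varphi_0(E)\in\mathcal X$. It does not depend on $v_0$.

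*Positive probability.* Let $Z=\{E\in J:\mathbb P[E\in\mathcal D]=0\}$. By Fubini, $|Z\cap\mathcal D|=0$ a.s., so $\sigma_0(Z\cap\mathcal D)=0$ a.s. by (2.1). By Lemma 2, all atoms of $\sigma_0$ in $J$ lie in $\mathcal D$. Hence $\int_Zp=0$. Thus $\mathbb P[E\in\mathcal D]>0$ for a.e. $E\in J$ with $p(E)>0$.

*Probability one.* Fix such an $E$, and let $\Omega$ be the event that $(H-E)\psi=\delta_0$ has a solution $\psi\in\mathcal X$. Up to null sets, $\Omega=\{E\in\mathcal D\}$. In one direction, take $\psi=\varphi_0(E)/(v_0-a_0(E))$. In the other, $\psi(0)\ne0$ because $E$ is a.s. not an eigenvalue of $H^0$, and then $\varphi_0(E)=\psi/\psi(0)$.

Freeze all variables but one, say $v_y$. Suppose solutions $\psi,\psi'$ exist for two values $v\neq v'$ of $v_y$. If $\psi'(y)=0$, then $\psi'$ is a solution for every value of $v_y$. Otherwise
$$\chi=\frac{\psi'-\psi}{(v-v')\psi'(y)}\in\mathcal X$$
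solves $(H-E)\chi=\delta_y$ when $v_y=v$. Then
$$\psi-\frac{t\,\psi(y)}{1+t\chi(y)}\,\chi$$
is a solution for $v_y=v+t$, with at most one exceptional $t$.

So the section of $\Omega$ in each variable is null or conull. By Kolmogorov's zero-one law, $\mathbb P[\Omega]=1$. Translation invariance gives regularity at every $x$.

*The remaining assertions.* If $E\in\mathcal D$ and $a_0(E)\ne v$, then by Lemma 3 the Borel transform of $\sigma_0^v$ has a finite real limit at $E$. By de la Vallée Poussin's theorem, such points form a $\sigma_0^v$-null set. Therefore
$$\sigma_0^v\big(\{E\in\mathcal D:a_0(E)\neq v\}\big)=0\quad\text{for every }v. \tag{3.2}$$

The energies $E\in\mathcal D$ with $a_0(E)=v_0$ are eigenvalues of $H$. So the continuous part of $\sigma_0$ does not charge $\mathcal D$. Let $\mathcal P=\{E:\mathbb P[E\in\mathcal D]=1\}$. Fubini and (2.1) give $\sigma_0(\mathcal P\setminus\mathcal D)=0$ a.s. Hence $p=k$ a.e. on $\mathcal P$.

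Let $\mathcal N$ be a Borel null set containing the non-Lebesgue points of $\rho$, and let $B=\{E\in\mathcal D:a_0(E)\in\mathcal N\}$. By (3.2), $\sigma_0^v(B)=0$ for $v\notin\mathcal N$. So $|B|=0$ by (2.1). By Fubini, for a.e. $E\in\mathcal P$ the number $a_0(E)$ is a.s. a Lebesgue point.

Finally, for a.e. $E$,
$$k(E)=\lim_{\eta\downarrow0}\ \mathbb E\,\frac1\pi\int\rho(v)\operatorname{Im}\frac1{v-a_0(E+i\eta)}\,dv .$$
By Lemma 3, $a_0(E+i\eta)$ tends to $a_0(E)$ nontangentially. Fatou's theorem on Poisson integrals and bounded convergence give (3.1). ∎

## 4. A resonant site

Fix an energy $E_0$ as in Proposition 5, and put
$$\nu=N^{-d},\qquad \varphi_x=\varphi_x(E_0),\qquad a_x=a_x(E_0),\qquad m_x=\|\varphi_x\|^2\ge1 .$$
These objects refer to $H$ on $\mathbb Z^d$. They are stationary in $x$, and those with index $x$ do not depend on $v_x$. The Green function of $H$ at $E_0$ is $G\delta_x=\varphi_x/(v_x-a_x)$.

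We treat infinite and finite volume at once. Let $H_N$ be either $H$ itself, with $X_N=\mathbb Z^d$, or an admissible operator on $X_N=\Lambda_N$ whose kinetic part is a function of $V|_{\Lambda_N^c}$. Write $G_N=(H_N-E_0)^{-1}$, and write $\varphi_x^N(z)$, $a_x^N(z)$ for the quantities (1.6) of $H_N$.

Fix a cube $U\supset[0,1]^d$, and let $x$ be uniformly distributed in $X_N\cap NU$, independently of $V$. For random quantities, $o(\cdot)$ and $O(\cdot)$ are meant in probability, jointly in $x$ and $V$. We assume
$$\|G_N\delta_x-G\delta_x\|=o(1),\qquad G_N(x,x)-G(x,x)=o(\nu). \tag{4.1}$$
This is trivial when $H_N=H$. For boxes it is checked in §6.

**Lemma 4.** *Fix $\zeta$ with $\operatorname{Im}\zeta>0$, and let $z=E_0+\nu\zeta$. Then*
$$\|\varphi_x^N(z)-\varphi_x\|=o(1),\qquad a_x^N(z)=a_x+\nu m_x(\zeta+o(1)). \tag{4.2}$$

*Proof.* We have $\varphi_x^N(E_0)=G_N\delta_x/G_N(x,x)$ and $a_x^N(E_0)=v_x-1/G_N(x,x)$. The variable $G(x,x)$ is nonzero, and the laws of $G(x,x)$ and $\|G\delta_x\|$ do not depend on $x$. So (4.1) gives
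$$\|\varphi^N_x(E_0)-\varphi_x\|=o(1),\qquad a_x^N(E_0)=a_x+o(\nu). \tag{4.3}$$

Use (2.4) and the bound $\|(H_N^x-z)^{-1}\|\le C/\nu$. For any $R$,
$$
\begin{aligned}
\|\varphi_x^N(z)-\varphi_x^N(E_0)\|\le\ & C\|\varphi^N_x(E_0)-\varphi_x\|+C\|\varphi_x1_{|y-x|>R}\|\\
&+C\nu\|\varphi_x\|\sum_{|y-x|\le R}\|(H_N^x-z)^{-1}\delta_y\| .
\end{aligned}
$$
The first term is $o(1)$. By (2.2) applied to $H_N^x$, the last term is $O(\nu^{1/2})$ for fixed $R$. The middle term has a law independent of $x$ and $N$, and it tends to $0$ as $R\to\infty$. This proves the first claim. The second then follows from (2.5) and (4.3). ∎

Define a random measure $\mu_N$ on $\mathbb R\times\mathbb R^d$ by
$$\mu_N(g)=\sum_{y\in X_N}\Big\langle\delta_y,\ g\big(N^d(H_N-E_0),\,y/N\big)\,\delta_y\Big\rangle. \tag{4.4}$$
Let $\mathcal G$ be the space of finite sums of functions
$$g(e,u)=h(u)\operatorname{Im}\frac1{e-\zeta}, \tag{4.5}$$
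with $\operatorname{Im}\zeta>0$ and $h$ real, continuous and supported in $U$.

For $e\in\mathbb R$, let $\mu_N^{x,e}$ be the measure (4.4) computed after replacing $v_x$ by $a_x+\nu m_xe$. Let $s_x(e)$ be the term $y=x$ in $\mu_N^{x,e}(g)$. The next statement says that this replacement adds one unit atom at $(e,x/N)$ and changes nothing else.

**Proposition 6.** *For $g\in\mathcal G$,*
$$\sup_{e\in\mathbb R}\big|\mu_N^{x,e}(g)-\mu_N(g)-g(e,x/N)\big|=o(1), \tag{4.6}$$
$$\int\big|m_xs_x(e)-g(e,x/N)\big|\,de=o(1). \tag{4.7}$$
*The left side of (4.7) is also bounded by a constant depending only on $g$.*

*Proof.* By linearity we may take $g$ as in (4.5). Put $z=E_0+\nu\zeta$ and
$$\zeta'=\frac{a_x^N(z)-a_x}{\nu m_x}.$$
Then $\operatorname{Im}\zeta'>0$, and $\zeta'=\zeta+o(1)$ by Lemma 4. Formula (1.7) gives
$$\mu_N^{x,e}(g)=\nu\sum_yh(y/N)\operatorname{Im}(H_N^x-z)^{-1}(y,y)+\operatorname{Im}\frac{\sum_yh(y/N)\,\varphi_x^N(z;y)^2}{m_x\,(e-\zeta')}. \tag{4.8}$$
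The first sum does not depend on $e$.

By Lemma 4, stationarity and the uniform continuity of $h$, the numerator in the second term equals $m_x(h(x/N)+o(1))$. Hence that term is $g(e,x/N)+o(1)$, uniformly in $e$.

The measure $\mu_N$ itself corresponds to $e=(v_x-a_x)/(\nu m_x)$. Since $v_x\ne a_x$ a.s., this value tends to infinity in modulus, in probability. There $g(e,x/N)=o(1)$, and (4.6) follows.

Formula (1.7) also gives
$$m_xs_x(e)=h(x/N)\operatorname{Im}\frac1{e-\zeta'}.$$
Each kernel $\operatorname{Im}(e-\zeta')^{-1}$ is positive with integral $\pi$, and it depends continuously on $\zeta'$ in $L^1(de)$. This proves (4.7) and the uniform bound. ∎

## 5. The Poisson limit

Let $Y=\mathbb R^d$ if $X_N=\mathbb Z^d$, and $Y=[0,1]^d$ if $X_N=\Lambda_N$.

**Proposition 7.** *Under (4.1), $\mu_N$ converges in distribution to the Poisson process on $\mathbb R\times Y$ of intensity $k(E_0)$.*

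*Proof.* By (2.1), for $g$ supported in $\mathbb R\times U$,
$$\mathbb E|\mu_N(g)|\le C_U\sup_u\int|g(e,u)|\,de. \tag{5.1}$$

Take first $g\in\mathcal G$, and set $\chi_N(t)=\mathbb Ee^{it\mu_N(g)}$. Then
$$\chi_N'(t)=i\,\mathbb E\big[\mu_N(g)e^{it\mu_N(g)}\big].$$
Expand the first factor by (4.4). In the term with index $x$, integrate over $v_x$ first and substitute $v_x=a_x+\nu m_xe$. This gives the exact formula
$$\chi_N'(t)=i\nu\sum_{x\in X_N\cap NU}\mathbb E\int\rho(a_x+\nu m_xe)\;m_xs_x(e)\;e^{it\mu_N^{x,e}(g)}\,de. \tag{5.2}$$

Since $a_x$ is a Lebesgue point of $\rho$ and the law of $(a_x,m_x)$ is fixed,
$$\int\frac{|\rho(a_x+\nu m_xe)-\rho(a_x)|}{1+e^2}\,de=o(1).$$
Combine this with Proposition 6. The integral in (5.2) equals
$$\rho(a_x)\,e^{it\mu_N(g)}F_t(x/N)+o(1),\qquad F_t(u)=\int g(e,u)\,e^{itg(e,u)}\,de .$$
The error is uniformly bounded, so its mean over $x$ and $V$ tends to zero. Therefore
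$$\chi_N'(t)=i\,\mathbb E\Big[e^{it\mu_N(g)}\ \nu\sum_{x\in X_N}F_t(x/N)\rho(a_x)\Big]+o(1). \tag{5.3}$$

The field $\rho(a_x)$ is a bounded stationary function of an IID field, with mean $k(E_0)$ by (3.1). The function $F_t$ is continuous and compactly supported. By the mean ergodic theorem, the sum in (5.3), with its factor $\nu$, converges in $L^1$ to $k(E_0)\int_YF_t$. Put
$$\Theta(t)=k(E_0)\int_Y\int\big(e^{itg(e,u)}-1\big)\,de\,du .$$
We have shown that $\chi_N'(t)-\Theta'(t)\chi_N(t)\to0$ for every $t$, and this difference is bounded by (5.1). Integrating $(\chi_Ne^{-\Theta})'$ from $0$ to $t$ gives
$$\chi_N(t)\to e^{\Theta(t)}. \tag{5.4}$$

Now let $g$ be real, continuous and compactly supported, and choose $U$ large. Then $g$ is a limit of elements of $\mathcal G$ in the norm on the right of (5.1). To see this, use a partition of unity in $u$, and the fact that Poisson kernels span a dense subspace of $L^1(de)$. By (5.1), the limit (5.4) extends to $g$. This is the criterion for convergence in distribution of random measures [Ka, Ch. 4], and $e^{\Theta}$ is the characteristic functional of the Poisson process. ∎

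*Proof of Proposition 2.* The centers $x_j$ are covariant under translations. Hence, for every $y$, every Borel set $B$ and every $R$,
$$\mathbb E\sum_{E_j\in B,\ x_j=y}\ \sum_{|x-y|>R}\xi_j(x)^2=\mathbb E\sum_{E_j\in B,\ |x_j|>R}\xi_j(0)^2. \tag{5.5}$$
The same identity without the restriction involving $R$ reads
$$\mathbb E\,\#\{j:E_j\in B,\ x_j=y\}=\int_Bp .$$
So $\Pi_N$ is locally finite. If $E_0$ is a Lebesgue point of $p$ with $p(E_0)=0$, the intensity of $\Pi_N$ tends to zero, and there is nothing more to prove.

Suppose now $p(E_0)>0$. Let $q_R$ be the density of the measure in (5.5), plus $k-p$. By dominated convergence, $q_R\downarrow k-p$ a.e. as $R\to\infty$ through the integers. By (3.1), we may assume that $E_0$ is a Lebesgue point of every $q_R$ and that $q_R(E_0)\to0$.

Take $H_N=H$. Let $g$ be continuous, compactly supported and zero for $|e|>T$, with modulus of continuity $\omega_g$. Put $e_j=N^d(E_j-E_0)$. The difference $\Pi_N(g)-\mu_N(g)$ consists of the contribution of the continuous spectrum to $-\mu_N(g)$, and of
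$$\sum_j\sum_x\xi_j(x)^2\big(g(e_j,x_j/N)-g(e_j,x/N)\big).$$

By (2.1), the terms with $|x-x_j|\le R$ contribute at most $C\omega_g(R/N)$ in mean. In every other nonzero term, $x$ or $x_j$ lies in a fixed cube of side $CN$. We use stationarity in the first case and (5.5) in the second. Including the continuous spectrum, this gives
$$\mathbb E|\Pi_N(g)-\mu_N(g)|\le C\omega_g(R/N)+CN^d\int_{|E-E_0|\le T\nu}q_R(E)\,dE .$$
Let $N\to\infty$ and then $R\to\infty$. The right side tends to zero, and Proposition 7 completes the proof. ∎

## 6. Finite boxes

Here $A=\Delta$ and $X_N=\Lambda$. Take $g(e,u)=f(e)h(u)$ with $h=1$ on $[0,1]^d$. Then
$$\mu_N(g)=\operatorname{Tr}f\big(N^d(H_N-E_0)\big).$$
By Proposition 7, it therefore suffices to verify (4.1). Since $\operatorname{dist}(x,\Lambda^c)\to\infty$ in probability, we have
$$\|1_{\Lambda^c}G\delta_x\|=o(1). \tag{6.1}$$

*Proof of Proposition 3(i).* The real symmetric matrix $1_\Lambda G1_\Lambda$ is a.s. invertible. Indeed, suppose that $f$ is supported in $\Lambda$ and $Gf$ vanishes on $\Lambda$. Then $Gf$ lies in the kernel of $H_{\Lambda^c}-E_0$, which is a.s. trivial by Lemma 1. So $f=0$.

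Let $M$ be the inverse matrix, and put $u_y=GM\delta_y$ for $y\in\Lambda$. Then $u_y$ equals $\delta_y$ on $\Lambda$ and solves $(H-E_0)u_y=0$ outside $\Lambda$. It is the only $\ell^2$ function with these properties, so it depends only on $V|_{\Lambda^c}$. Moreover
$$M\delta_y=(H-E_0)u_y=(H_\Lambda-E_0)\delta_y+1_\Lambda\Delta(1_{\Lambda^c}u_y).$$
The last term is $B_N\delta_y$, which gives a meaning to (1.4).

Thus $H_N=H_\Lambda+B_N$ is admissible and $G_N=1_\Lambda G1_\Lambda$. The first condition in (4.1) is (6.1), and the second holds with zero error. ∎

*Proof of Proposition 3(ii).* Let $H_N=H_\Lambda$ and $\psi=G\delta_x$. Let $\partial$ be the set of sites of $\Lambda$ adjacent to $\Lambda^c$, and let $\partial'$ be the set of sites of $\Lambda^c$ adjacent to $\Lambda$. Put
$$b=1_\Lambda\Delta(1_{\Lambda^c}\psi),\qquad \beta=\|1_{\partial\cup\partial'}\psi\| .$$
Then $b$ is supported in $\partial$, $\|b\|\le2d\beta$, and $(H_\Lambda-E_0)(1_\Lambda\psi)=\delta_x-b$. Hence
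$$G_N\delta_x=1_\Lambda\psi+G_Nb,\qquad G_N(x,x)-G(x,x)=(\psi,b)+(G_Nb,b). \tag{6.2}$$

We claim that
$$\beta^2=o(N^{1-2d}),\qquad \|G_N1_\partial\|^2=O(N^{2d-1}),\qquad\|1_\partial G_N1_\partial\|=O(N^{d-1}). \tag{6.3}$$

For the first estimate, note that by stationarity $\beta^2$ has the law of
$$\sum_{y:\ x+y\in\partial\cup\partial'}G(y,0)^2 .$$
Discard the sites $x$ within distance $\varepsilon N$ of $\partial\cup\partial'$, which have probability $O(\varepsilon)$ for large $N$. For a given $y$, the condition $x+y\in\partial\cup\partial'$ holds for at most a fraction $C/N$ of the sites $x$. So the average of the sum over the remaining $x$ is at most
$$\frac CN\sum_{|y|\ge\varepsilon N}G(y,0)^2 .$$
By the last assertion of Proposition 5, this is a.s. $o(N^{1-2d})$. Markov's inequality in $x$, followed by $\varepsilon\to0$, gives the estimate.

For the second, the resolvent identity yields
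$$\|G_N1_\partial\|\le(1+\nu\|G_N\|)\,\|(H_\Lambda-E_0-i\nu)^{-1}1_\partial\|_{HS}.$$
The first factor is $O(1)$ by (2.3). By (2.2), the square of the second has mean at most $C|\partial|/\nu\le CN^{2d-1}$.

For the third, Schur's formula writes $1_\partial G_N1_\partial=(V|_\partial+A')^{-1}$. Here $A'$ is a real symmetric matrix depending only on $V|_{\Lambda\setminus\partial}$. Apply (2.3) on $X=\partial$. This proves (6.3).

Inserting (6.1) and (6.3) in (6.2), we obtain
$$\|G_N\delta_x-G\delta_x\|\le o(1)+2d\beta\,\|G_N1_\partial\|=o(1),$$
$$|G_N(x,x)-G(x,x)|\le C\beta^2\big(1+\|1_\partial G_N1_\partial\|\big)=o(N^{-d}).$$
This is (4.1). ∎
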